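\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\Sph{\mathbb S}
\def\N{\mathcal N}
\def\e{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{q}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Partially hyperbolic actions]{Partially hyperbolic actions of higher rank lattices without algebraic factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture in the Zimmer program predicts that an action of a higher rank semisimple Lie group, or of a lattice in such a group, has an algebraic factor as soon as one element is partially hyperbolic. We disprove it. Using hyperbolic dynamics in the fibers of a principal torus bundle, we construct partially hyperbolic actions of $SL(n,\Z)$, $n\ge3$, on closed simply connected manifolds. A second construction gives volume preserving, mixing counterexamples for every higher rank group and all of its lattices.
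\end{abstract}
\maketitle

\section{Introduction}

Consider a smooth action of a group on a closed manifold $M$. We call the action {\it partially hyperbolic} if some element acts by a partially hyperbolic diffeomorphism $F$. We use the most restrictive of the usual definitions: there are a continuous $DF$-invariant splitting $TM=E^s\oplus E^c\oplus E^u$ with $E^s,E^u\neq0$, a Riemannian metric and a number $\lambda>1$ such that
$$
\|DF(v^s)\|<\lambda^{-1}<\|DF(v^c)\|<\lambda<\|DF(v^u)\|
$$
for all unit vectors $v^s\in E^s$, $v^c\in E^c$, $v^u\in E^u$.

By a {\it higher rank group} we mean the group $G$ of real points of a simply connected semisimple real algebraic group whose simple factors all have real rank at least two. The basic example is $SL(n,\R)$, $n\ge3$. Let $\Gamma$ be $G$ or a lattice in $G$. An {\it algebraic $\Gamma$-space} is a double coset space
$$
Y=K\backslash H/J,
$$
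where $H$ is a second countable Lie group, $J$ is a closed subgroup, $K$ is a compact subgroup, and $\Gamma$ acts by left translations through a continuous homomorphism $\rho\colon\Gamma\to H$ whose image normalizes $K$. We call $Y$ {\it regular} if $K$ acts freely on $H/J$, so that $Y$ is a smooth manifold. The group $H$ need not be connected; it can be, for instance, a transitive group of affine maps. Thus the regular algebraic spaces include the affine actions on infranilmanifolds and on compact homogeneous and bi-homogeneous manifolds, as well as the projective actions on flag manifolds. The non-regular ones include orbifolds such as $\T^n/\pm1$.

It is expected that some uniform hyperbolicity forces an action of $\Gamma$ to come from an algebraic one. The following conjecture is recorded among the global rigidity problems in Gorodnik's list~\cite{Go}; see also~\cite{DSVX}. The wording is ours.

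\begin{conj}\label{conj}
Every partially hyperbolic action of a higher rank group, or of a lattice in such a group, is semiconjugate to a non-trivial algebraic action.
\end{conj}

There is a good deal of supporting evidence. Semiconjugacies to algebraic actions were constructed, under hypotheses on the fundamental group, by Margulis--Qian~\cite{MQ}, Fisher--Whyte~\cite{FW} and Brown--Rodriguez Hertz--Wang~\cite{BRHW}. Damjanovi\'c, Spatzier, Vinhage and Xu~\cite{DSVX} proved that volume preserving actions of higher rank groups which are totally partially hyperbolic and accessible are bi-homogeneous up to a finite cover. Partially hyperbolic lattice actions on 2-step nilmanifolds are treated in~\cite{LS}. For recent work on Anosov actions and on real analytic actions see~\cite{LM} and~\cite{RHW}. In the other direction, Katok--Lewis~\cite{KL}, Benveniste~\cite{Be} and Fisher~\cite{Fi} built non-algebraic actions by blowing up and gluing. One can make these partially hyperbolic by taking a product with a fast algebraic action, but such a product satisfies the conjecture.

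\begin{theorem}[Main Theorem]\label{thm_main}
For every $n\ge3$ there is a real analytic action of $SL(n,\Z)$ on a closed simply connected manifold $M$ of dimension $n^2+5n$ with the following properties.
\begin{enumerate}
\item If $\gamma$ and $\gamma^{-1}$ have different spectral radii, then $\gamma$ acts by a partially hyperbolic diffeomorphism.
\item The action preserves a probability measure equivalent to volume, and is weakly mixing with respect to it.
\item If $\Gamma\subset SL(n,\Z)$ has finite index, then every continuous $\Gamma$-equivariant map from $M$ to a regular algebraic $\Gamma$-space is constant.
\end{enumerate}
\end{theorem}

\begin{remark}
For $n=3$ the condition in (1) says exactly that $\gamma$ is a hyperbolic matrix, and such a $3\times3$ block gives examples for every $n$. Hence Conjecture~\ref{conj} is false. We know of no earlier partially hyperbolic action of a higher rank lattice on a closed simply connected manifold.
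\end{remark}

The density of the invariant measure in (2) vanishes on a set of codimension two, and the action does have a non-regular algebraic factor. One might therefore try to repair the conjecture by assuming an invariant volume, by admitting orbifolds, or by restricting to connected groups. None of this helps.

\begin{theorem}\label{thm_volume}
Every higher rank group $G\subset SL(n,\R)$ has a real analytic, volume preserving, mixing action on a closed connected manifold $M$ with the following properties.
\begin{enumerate}
\item Every $g\in G$ with an eigenvalue off the unit circle acts by a partially hyperbolic diffeomorphism.
\item Let $\Gamma$ be $G$ or any lattice in $G$. Let $M'\to M$ be a connected finite covering with an action of $\Gamma$ that covers the given one. Then every continuous $\Gamma$-equivariant map from $M'$ to an algebraic $\Gamma$-space, regular or not, is constant.
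\end{enumerate}
\end{theorem}

Every lattice in $G$ contains elements as in (1), so the conjecture fails for each higher rank group and for each of its lattices. The manifolds in Theorem~\ref{thm_volume} have large fundamental groups, and we have not been able to combine the two theorems.

\begin{q}
Does a higher rank lattice admit a volume preserving partially hyperbolic action on a closed simply connected manifold?
\end{q}

The idea behind the Main Theorem is due to Gogolev, Ontaneda and Rodriguez Hertz~\cite{GORH}, who used it for a single diffeomorphism. Section~\ref{sec_informal} recalls it and explains what has to change for a lattice. Sections~\ref{sec_growth} and~\ref{sec_maps} contain tools common to both theorems, which are proved in Sections~\ref{sec_proof} and~\ref{sec_volume}.

\section{Informal description of the construction}\label{sec_informal}

Let $E\to X$ be a principal $\T^k$-bundle and let $A$ be an automorphism of $\T^k$. Following~\cite{GORH}, a map $F\colon E\to E$ is an {\it $A$-map} if $F(y.\theta)=F(y).A(\theta)$ for all $y\in E$ and $\theta\in\T^k$. A diffeomorphism $f$ of $X$ lifts to an $A$-map when it acts on the Euler class by the matrix $A$. If $A$ expands and contracts more strongly than $Df$, then the lift is partially hyperbolic. At the same time the Euler class can make every loop in the fiber contractible in $E$. For us the point is that the hyperbolic torus is then present in the dynamics without being a factor of it.

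In~\cite{GORH} the base is the Kummer surface. We use its higher dimensional analogue, on which $SL(n,\Z)$ acts, and meet two difficulties.

First, lifts of individual elements need not satisfy the relations of the group. We therefore obtain the bundle from a nilmanifold on which the whole group acts.

Second, the fiber does not dominate the base. Write $e^a$ and $e^b$ for the spectral radii of $\gamma$ and $\gamma^{-1}$. The extreme exponents in the fiber are $2a$ and $-2b$. On the exceptional divisor the base has the same exponents $2a$ and $-2b$ in the normal direction, and exponents $\pm(a+b)$ in the tangential directions. In~\cite{GORH} the map is perturbed near the divisor, but such a perturbation does not respect the relations either. Instead we halve the normal exponents by changing the smooth structure, a device which Katok and Lewis~\cite{KL} used to obtain an invariant volume. If $a>b$, the fiber now dominates on the unstable side only. Taking the product with the dual action gives domination on both sides.

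Theorem~\ref{thm_volume} also uses a torus bundle whose fiber dominates the base. There the base is made by the gluing of Katok and Lewis, twisted by an element of the centralizer as in the work of Benveniste~\cite{Be} and Fisher~\cite{Fi}.

Both examples are homogeneous on an open dense set. We show that an equivariant map to an algebraic space has constant speed along each homogeneous flow on this set. The way in which the set is compactified then forces the speeds to vanish.

\section{Preliminaries on growth rates}\label{sec_growth}

Let $F$ be a diffeomorphism of a closed manifold. Let $\mathcal E$ be a continuous vector bundle over a compact invariant set on which $DF$ induces an automorphism. The {\it growth rate}
$$
\chi(F,\mathcal E)=\lim_{m\to\infty}\frac1m\log\sup_x\|DF^m|_{\mathcal E(x)}\|
$$
does not depend on the choice of a continuous norm. We write $\chi(F)$ when $\mathcal E$ is the whole tangent bundle.

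\begin{lemma}\label{lemma_growth}
Let $f$ be a diffeomorphism of a closed manifold $B$ and let $D\subset B$ be a closed invariant set with $\chi(f,TB|_D)\le\chi$. Assume that $B\setminus D$ has a Riemannian metric, which need not extend to $B$, in which
$$
\limsup_{m\to\infty}\frac1m\log\|D_xf^m\|\le\chi\quad\text{for all }x\in B\setminus D.
$$
Then $\chi(f)\le\chi$.
\end{lemma}

\begin{proof}
By a theorem of Schreiber~\cite{Sc}, $\chi(f)$ is the supremum of the top Lyapunov exponents of the ergodic invariant measures. For a measure carried by $D$ this exponent is at most $\chi$. Any other ergodic measure is carried by $B\setminus D$, and almost every point returns infinitely often to a compact subset of $B\setminus D$. On this subset the given metric is comparable to a metric on $B$. Computing the exponent along the return times gives the bound.
\end{proof}

The next lemma is a form of the criterion in~\cite[Section 8]{GORH}, which rests on~\cite[Lemma 2.18]{HPS}.

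\begin{lemma}\label{lemma_ph}
Let $p\colon M\to B$ be a smooth fiber bundle of closed manifolds, and let $F$ be a diffeomorphism of $M$ covering a diffeomorphism $f$ of $B$. Assume that $\ker Dp=E^s\oplus E^0\oplus E^u$ is a continuous invariant splitting with $E^s,E^u\ne0$, and that for some $\chi\ge0$
$$
\chi(f^{\pm1})\le\chi,\quad \chi(F^{\pm1},E^0)\le\chi,\quad \chi(F,E^s)<-\chi,\quad\chi(F^{-1},E^u)<-\chi .
$$
Then $F$ is partially hyperbolic, with stable bundle $E^s$ and unstable bundle $E^u$.
\end{lemma}

\begin{proof}
Choose a continuous complement $\mathcal C$ to $E^s\oplus E^u$ and write
$$
DF=\begin{pmatrix}T&S\\0&Q\end{pmatrix}\quad\text{on }(E^s\oplus E^u)\oplus\mathcal C .
$$
Let $S^s$ and $S^u$ be the two components of $S$. The map $Q$ represents $DF$ on $TM/(E^s\oplus E^u)$. This bundle has the invariant subbundle $E^0$ with quotient $p^*TB$. The growth rate of a block triangular map is the larger of the rates of its diagonal blocks, so $Q$ and $Q^{-1}$ have growth rate at most $\chi$. Hence the series
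$$
\Phi=\sum_{j\ge0}T^jS^sQ^{-j-1}-\sum_{j\ge0}T^{-j-1}S^uQ^{j}
$$
converge uniformly. They define a bundle map $\Phi\colon\mathcal C\to E^s\oplus E^u$ with $\Phi Q=T\Phi+S$. The graph $E^c$ of $\Phi$ is an invariant complement to $E^s\oplus E^u$, and $\chi(F^{\pm1},E^c)\le\chi$.

Pick $\eta>0$ such that $\chi(F,E^s)$ and $\chi(F^{-1},E^u)$ are less than $-\chi-3\eta$. On $E^s$, $E^c$ and $E^u$ use the squared norms
$$
\sum_{m\ge0}e^{2(\chi+3\eta)m}\|DF^mv\|^2,\quad
\sum_{m\in\Z}e^{-2(\chi+\eta)|m|}\|DF^mv\|^2,\quad
\sum_{m\ge0}e^{2(\chi+3\eta)m}\|DF^{-m}v\|^2 .
$$
The inequalities in the definition then hold with $\lambda=e^{\chi+2\eta}$. They persist when the metric is approximated by a smooth one.
\end{proof}

\section{Equivariant maps to algebraic spaces}\label{sec_maps}

In this section $\Gamma$ is a lattice in a higher rank group $G$. We use two known results. The first is Margulis superrigidity~\cite{Ma}; for this form see~\cite[Section 3]{FM}.

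\begin{theorem}\label{thm_super}
Let $\pi$ be a homomorphism from $\Gamma$ to a real linear algebraic group $\mathcal A$. After replacing $\Gamma$ with a subgroup of finite index, we have $\pi(\gamma)=\sigma(\gamma)\kappa(\gamma)$. Here $\sigma\colon G\to\mathcal A$ is a continuous homomorphism, and $\kappa\colon\Gamma\to\mathcal A$ is a homomorphism whose image is relatively compact and commutes with $\sigma(G)$.
\end{theorem}

The second is Ratner's measure classification~\cite{Ra}, in the generality given by Shah~\cite{Sh}.

\begin{theorem}\label{thm_ratner}
Let $\Omega$ be the quotient of a Lie group, not necessarily connected, by a closed subgroup. Let $G_1$ be a subgroup generated by $\Ad$-unipotent elements, and let $\nu$ be an ergodic $G_1$-invariant probability measure on $\Omega$. Then there is a closed subgroup $R\supset G_1$ such that $\nu$ is $R$-invariant and the support of $\nu$ is a single closed $R$-orbit.
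\end{theorem}

An {\it affine $\Gamma$-manifold} is a closed connected manifold $N$ with a volume, together with
\begin{enumerate}
\item a transitive, locally free, volume preserving action of a connected Lie group $P$;
\item a continuous homomorphism $\sigma_0\colon G\to\Aut(P)$;
\item a volume preserving action of $\Gamma$ such that $\gamma(px)=\sigma_0(\gamma)(p)\,\gamma(x)$.
\end{enumerate}

Let $Y=K\backslash Z$, where $Z=H/J$, be an algebraic $\Gamma$-space. Lie algebras are denoted by the corresponding German letters, and $\mathfrak j_z\subset\mathfrak h$ is the Lie algebra of the stabilizer of $z\in Z$. Fix an $\Ad(K)$-invariant inner product on $\mathfrak h$. The quotient norms on $T_zZ=\mathfrak h/\mathfrak j_z$ form a $K$-invariant Riemannian metric on $Z$. We write $\dist$ for the resulting distance between $K$-orbits.

\begin{prop}\label{prop_speed}
Let $N$ be a weakly mixing affine $\Gamma$-manifold, let $U\subset N$ be an open invariant set of full measure, and let $\varphi\colon U\to Y$ be continuous and equivariant. Then the following hold.
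\begin{enumerate}
\item The map $\varphi$ extends to a continuous map $\varphi\colon N\to Y$ which lifts locally to smooth maps into $Z$.
\item There is a seminorm $\|\cdot\|_\varphi$ on $\mathfrak p$ such that, for all $\xi\in\mathfrak p$ and all $x\in N$,
$$
\lim_{t\to0}\frac{\dist\big(\varphi(\exp(t\xi)x),\varphi(x)\big)}{|t|}=\|\xi\|_\varphi .
$$
\item If $\|\xi\|_\varphi=0$, then $\varphi$ is invariant under the flow $\exp(t\xi)$.
\end{enumerate}
\end{prop}

Applying measure classification to the graph of a map is a standard method, which goes back to Ratner; compare~\cite{Wi}. What we need is that (2) holds at every point, including the points outside $U$.

\begin{proof}
{\it Step 1: suspension.} Weak mixing passes to subgroups of finite index. So, by Theorem~\ref{thm_super} with $\mathcal A=\Aut(\mathfrak h)$, we may assume that $\Ad\rho(\gamma)=\sigma(\gamma)\kappa(\gamma)$. Let $C$ be the closure of $\kappa(\Gamma)$ and let $\bar G=G\times C$. The map $\gamma\mapsto(\gamma,\kappa(\gamma))$ embeds $\Gamma$ in $\bar G$ as a lattice.

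Let $\tilde H$ be the simply connected group with Lie algebra $\mathfrak h$. The group $Q=P\times\tilde H$ acts on $N\times Z$ with open orbits. An element $(g,c)\in\bar G$ acts on $Q$ by the automorphism $\sigma_0(g)\times\sigma(g)c$. For $\gamma\in\Gamma$, $q\in Q$ and $w\in N\times Z$ we have $\gamma(qw)=(\gamma\cdot q)\gamma(w)$.

Let $\Omega$ be the quotient of $\bar G\times N\times Z$ by the relation $(g\gamma,w)\sim(g,\gamma w)$. The formulas
$$
g'[g,w]=[g'g,w],\qquad q[g,w]=[g,(g^{-1}\cdot q)w]
$$
define an action of $\bar G\ltimes Q$ on $\Omega$ with open orbits. Thus $\Omega$ is a countable disjoint union of homogeneous spaces. Define $\Omega_0$ in the same way with $Z$ omitted. Then $\bar G\ltimes P$ acts on $\Omega_0$ transitively and locally freely, and the projection $\Omega\to\Omega_0$ is equivariant. The action of $\Gamma$ is ergodic on $C$ and weakly mixing on $N$, hence ergodic on $C\times N$. Therefore $G$ acts ergodically on $\Omega_0$.

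\smallskip
{\it Step 2: the graph is homogeneous.} For $x\in U$ let $m_x$ be the $K$-invariant probability measure on the orbit $\varphi(x)\subset Z$. Since $\rho(\Gamma)$ normalizes $K$, the measure $\int\delta_x\times m_x\,dx$ on $N\times Z$ is $\Gamma$-invariant. Together with Haar measure on $\bar G/\Gamma$ it gives a $G$-invariant probability measure on $\Omega$. Almost every ergodic component projects to the volume on $\Omega_0$ and is carried by
$$
\{[g,x,z]: x\in U,\ z\in\varphi(x)\}.
$$
Fix such a component $\nu$. The group $G$ is generated by unipotent one-parameter subgroups, and these are $\Ad$-unipotent in $\bar G\ltimes Q$. By Theorem~\ref{thm_ratner}, the support $S$ of $\nu$ is a closed orbit of a closed subgroup $R\subset\bar G\ltimes Q$.

The projection $S\to\Omega_0$ is $R$-equivariant, so it has constant rank. Its image has full measure, so it is a submersion by Sard's theorem. Hence $\mathfrak r$ projects onto the Lie algebra of $\bar G\ltimes P$. It follows that the image of $S$ is a union of components of $\Omega_0$, and thus is all of $\Omega_0$. It also follows that there is a linear map
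\begin{equation}\label{eq_lift}
\mathfrak p\to\mathfrak h,\quad \xi\mapsto\xi',\qquad\text{with }(\xi,\xi')\in\mathfrak r .
\end{equation}

\smallskip
{\it Step 3: the extension.} Let $\tilde S\subset\bar G\times N\times Z$ be the preimage of $S$. The set of $[g,x,z]$ with $x\in U$ and $z\notin\varphi(x)$ is open and $\nu$-null, so it misses $S$. Thus $\varphi(x)=Kz$ whenever $(g,x,z)\in\tilde S$ and $x\in U$.

The projection $\tilde S\to N$ is a surjective submersion, so a smooth local section passes through each point of $\tilde S$. Over $U$, the $Z$-component of such a section is a lift of $\varphi$. Since $U$ is dense and $Y$ is Hausdorff, any two sections induce the same map to $Y$ on their common domain. This proves (1). It also shows that $\varphi(x)=Kz$ for all $(g,x,z)\in\tilde S$.

\smallskip
{\it Step 4: the speed.} The formula $[g,x,z]\mapsto g\cdot\mathfrak j_z$ defines a continuous map from $\Omega$ to a Grassmannian of $\mathfrak h$. It is equivariant when $G$ acts on the Grassmannian through $\sigma$. A recurrent point of a unipotent transformation of a Grassmannian is fixed. So, by Poincar\'e recurrence, the restriction of this map to $S$ is invariant under the unipotent elements of $G$, and hence under $G$. By ergodicity it is a constant $\mathfrak j$.

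Given $x\in N$, choose $z$ with $(e,x,z)\in\tilde S$. Then $\mathfrak j_z=\mathfrak j$. By~\eqref{eq_lift} the curve $(e,\exp(t\xi)x,\exp(t\xi')z)$ stays in $\tilde S$, so
$$
\varphi(\exp(t\xi)x)=K\exp(t\xi')z .
$$
The limit in (2) is therefore the length of the component of the velocity of $\exp(t\xi')z$ which is normal to the compact submanifold $Kz$. This length is the quotient norm of $\xi'$ in $\mathfrak h/(\mathfrak k+\mathfrak j)$. It is a seminorm in $\xi$ and does not depend on $x$, which proves (2). Finally, a curve whose speed is zero at all times is constant, which proves (3).
\end{proof}

\section{The base space --- a Kummer manifold}\label{sec_base}

Fix $n\ge3$ and identify $\R^n\times\R^n$ with $\C^n$. A matrix $\gamma\in SL(n,\Z)$ acts complex linearly by $(x,y)\mapsto(\gamma x,\gamma y)$, and this action descends to $\T^{2n}$. We denote by $a(\gamma)\ge0$ the logarithm of the spectral radius of $\gamma$. Let $\Sigma\subset\T^{2n}$ be the finite set of points fixed by $-1$. We resolve the singularities of $\T^{2n}/\pm1$ at $\Sigma$.

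Let $\mathcal O$ be the quotient of $\Sph^{2n-1}\times\C$ by the free circle action $(u,\zeta)\mapsto(e^{it}u,e^{-2it}\zeta)$. It is a complex line bundle over $\C P^{n-1}$. The map
\begin{equation}\label{eq_beta}
\beta(v)=\big[\,v/|v|,\ |v|\,\big]
\end{equation}
is a real analytic diffeomorphism from $(\C^n\setminus0)/\pm1$ to the complement of the zero section. It conjugates $\gamma$ to the map
\begin{equation}\label{eq_action}
[u,\zeta]\mapsto\big[\,\gamma u/|\gamma u|,\ |\gamma u|\,\zeta\,\big],
\end{equation}
which is real analytic on all of $\mathcal O$.

Let $\mathcal O'\subset\mathcal O$ be the set where $|\zeta|<1/4$. Define $X$ by gluing $\mathcal O'\times\Sigma$ to $(\T^{2n}\setminus\Sigma)/\pm1$, identifying $(\beta(v),p)$ with $\pm(p+v)$ for $0<|v|<1/4$. Then $X$ is a closed real analytic manifold. By~\eqref{eq_action}, the group $SL(n,\Z)$ acts on $X$ by real analytic diffeomorphisms $f_\gamma$.

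\begin{remark}
The usual holomorphic resolution has $|v|^2$ in the second coordinate of~\eqref{eq_beta}. Our choice gives a topologically conjugate action with smaller derivatives.
\end{remark}

\begin{prop}\label{prop_base}
For every $\gamma\in SL(n,\Z)$ we have $\chi(f_\gamma)\le a(\gamma)+a(\gamma^{-1})$.
\end{prop}

\begin{proof}
Let $D=\C P^{n-1}\times\Sigma$. In the flat metric on $X\setminus D$ we have $\|Df_\gamma^m\|=\|\gamma^m\|$. Next, consider~\eqref{eq_action} as a map of $\Sph^{2n-1}\times\C$. At a point $(u,0)$ its derivative is block diagonal. The first block has norm at most $\|\gamma\|/|\gamma u|$, and the second has norm $|\gamma u|$. Both are at most $\|\gamma\|\|\gamma^{-1}\|$, because $\|\gamma^{-1}\|\ge1$. Applying this to $\gamma^m$ gives $\chi(f_\gamma,TX|_D)\le a(\gamma)+a(\gamma^{-1})$. Now use Lemma~\ref{lemma_growth}.
\end{proof}

\section{A simply connected principal bundle with $A$-maps}\label{sec_bundle}

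Let $\Sym^2\R^n$ be the space of homogeneous quadratic polynomials in the basis vectors $e_1,\dots,e_n$, and write $xy$ for the product of $x,y\in\R^n$. Its dimension is $k=n(n+1)/2$. The monomials $e_ie_j$ span a lattice $\Sym^2\Z^n$, and we put $\T^k=\Sym^2\R^n/\Sym^2\Z^n$.

Let $\N=\R^n\times\R^n\times\Sym^2\R^n$ be the nilpotent group with multiplication
$$
(x,y,z)(x',y',z')=(x+x',\ y+y',\ z+z'+2xy').
$$
Let $\Delta=\Z^n\times\Z^n\times\Sym^2\Z^n$ and $N=\N/\Delta$. Then $N\to\T^{2n}$ is a principal $\T^k$-bundle. We view $\C^n=\R^n\times\R^n$ as a subspace of the Lie algebra of $\N$, with
$$
\exp(v)=(x,y,xy)\quad\text{for }v=(x,y).
$$
The identity
\begin{equation}\label{eq_generate}
\exp(x,0)\exp(0,y)=\exp(x,y)\,(0,0,xy)
\end{equation}
shows that $\exp(\C^n)$ generates $\N$, and that $\exp(\Z^{2n})$ generates $\Delta$.

The group $SL(n,\R)$ acts on $\N$ by the automorphisms
$$
(x,y,z)\mapsto(gx,gy,(\Sym^2g)z).
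$$
They commute with the involutive automorphism $\iota(x,y,z)=(-x,-y,z)$. Both $\iota$ and $SL(n,\Z)$ preserve $\Delta$, and hence act on $N$. If $v=(x,y)$, a direct computation gives
\begin{equation}\label{eq_fixed}
\iota(x,y,z)\exp(2v)=(x,y,z).
\end{equation}
Taking $2v\in\Z^{2n}$, we see that $\iota$ fixes every point of the preimage $\hat\Sigma\subset N$ of $\Sigma$.

The map $(v,w)\mapsto\exp(v)w$, where $|v|<1/4$ and $w\in\hat\Sigma$, parametrizes a tubular neighborhood of $\hat\Sigma$. In these coordinates, for small $v$,
\begin{equation}\label{eq_coordinates}
\iota(v,w)=(-v,w),\qquad\gamma(v,w)=(\gamma v,\gamma w),\qquad(v,w).\theta=(v,w.\theta).
\end{equation}
Define $E$ by gluing $\mathcal O'\times\hat\Sigma$ to $E_0=(N\setminus\hat\Sigma)/\iota$, identifying $(\beta(v),w)$ with the class of $\exp(v)w$.

\begin{prop}\label{prop_bundle}
The space $E$ is a real analytic principal $\T^k$-bundle over $X$. The group $SL(n,\Z)$ acts on $E$ by real analytic diffeomorphisms $F_\gamma$, and $F_\gamma$ is a $\Sym^2\gamma$-map covering $f_\gamma$.
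\end{prop}

\begin{proof}
The involution $\iota$ commutes with $\T^k$ and covers a free involution of $\T^{2n}\setminus\Sigma$. So all the assertions hold for $E_0\to(\T^{2n}\setminus\Sigma)/\pm1$. By~\eqref{eq_coordinates}, both actions extend over $\mathcal O'\times\hat\Sigma$. The torus acts on the second factor, and $\gamma$ acts near the zero section by the product of~\eqref{eq_action} with $\gamma|_{\hat\Sigma}$.
\end{proof}

\begin{prop}\label{prop_sc}
The manifold $E$ is simply connected.
\end{prop}

\begin{proof}
The complement of $E_0$ in $E$ has codimension two, so $\pi_1(E_0)\to\pi_1(E)$ is onto. The preimage of $\hat\Sigma$ in $\N$ has codimension $2n\ge3$, so its complement is the universal cover of $E_0$. The deck group $\pi_1(E_0)$ is generated by $\iota$ and the right translations by $\Delta$. By~\eqref{eq_generate} it is generated by the maps
$$
j_v(g)=\iota(g)\exp(v),\qquad v\in\Z^{2n}.
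$$
It remains to check that each $j_v$ becomes trivial in $\pi_1(E)$.

By~\eqref{eq_fixed}, the map $j_v$ fixes $g=\exp(v/2)$. Let $w=g\Delta\in\hat\Sigma$, and fix $u\in\Sph^{2n-1}$ and $0<\e<1/4$. The path
$$
t\mapsto\exp(\e e^{it}u)\,g,\qquad 0\le t\le\pi,
$$
joins $\exp(\e u)g$ to its image under $j_v$. So its projection to $E_0$ represents the conjugacy class of $j_v$. In $\mathcal O'\times\hat\Sigma$ this projection is the loop
$$
t\mapsto([e^{it}u,\e],w)=([u,\e e^{2it}],w),
$$
which bounds the disk $\{([u,\zeta],w):|\zeta|\le\e\}$.
\end{proof}

\section{Proof of the Main Theorem~\ref{thm_main}}\label{sec_proof}

Let $\gamma^*$ denote the inverse transpose of $\gamma$. Put $M=E\times E$ and let $\gamma$ act on $M$ by $F_\gamma\times F_{\gamma^*}$. By Proposition~\ref{prop_sc} the manifold $M$ is simply connected. Its dimension is $2(2n+k)=n^2+5n$.

\smallskip
{\it Partial hyperbolicity.} Let $a=a(\gamma)$ and $b=a(\gamma^{-1})=a(\gamma^*)$, and assume that $a\neq b$. By Proposition~\ref{prop_bundle}, $\gamma$ acts on the principal $\T^{2k}$-bundle $M\to X\times X$ by an $A$-map, where
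$$
A=\Sym^2\gamma\oplus\Sym^2\gamma^* .
$$
The torus action trivializes the vertical bundle, and in this trivialization the derivative is the constant matrix $A$. Put $\chi=a+b$. By Proposition~\ref{prop_base}, the base map and its inverse have growth rate at most $\chi$. On the other hand, both $A$ and $A^{-1}$ have spectral radius
$$
e^{2\max(a,b)}>e^{\chi}.
$$
Let $E^s$, $E^0$ and $E^u$ be the sums of the generalized eigenspaces of $A$ for the eigenvalues with modulus in $(0,e^{-\chi})$, $[e^{-\chi},e^\chi]$ and $(e^\chi,\infty)$, respectively. Then $E^s$ and $E^u$ are non-zero, and Lemma~\ref{lemma_ph} gives (1).

\smallskip
{\it Weak mixing.} Let $\Gamma\subset SL(n,\Z)$ have finite index, and let it act on $N\times N$ by $\gamma\times\gamma^*$. This is an affine $\Gamma$-manifold with $P=\N\times\N$. The set $U=(N\setminus\hat\Sigma)^2$ is an equivariant four-sheeted cover of $E_0\times E_0$, which has full measure in $M$. So the volume of $N\times N$ projects to an invariant measure on $M$ which is equivalent to volume.

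We check that $\Gamma$ is weakly mixing on $N\times N$, that is, ergodic on $(N\times N)^2$. This manifold is a principal torus bundle over a torus. The characters of the fiber and of the base form lattices in direct sums of copies of $\R^n$, $\Sym^2\R^n$ and their duals. These representations of $SL(n,\R)$ have no non-zero invariant vectors, and subgroups of finite index in $\Gamma$ are Zariski dense. Hence every non-trivial character has an infinite $\Gamma$-orbit.

Decompose an invariant $L^2$ function according to the characters of the fiber. Components in the same orbit have equal norms, so only the trivial character occurs. Thus the function is defined on the base, and by the same argument it is constant. This proves (2).

\smallskip
{\it Absence of factors.} Let $Y$ be a regular algebraic $\Gamma$-space and let $M\to Y$ be continuous and equivariant. Let $\varphi$ be its composition with $U\to M$. By Proposition~\ref{prop_speed}, $\varphi$ extends to $N\times N$. Since $K$ acts freely, $Z\to Y$ is a Riemannian submersion of manifolds. So the extension is smooth, and $\|\xi\|_\varphi$ is the length of its derivative along $\xi$ at any point.

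The map $\varphi$ is invariant under $\iota\times id$ and $id\times\iota$ on $U$, and therefore everywhere. Let $x_0\in N\times N$ be the identity coset, and let $\xi$ belong to the subspace $\C^n$ of the Lie algebra of either factor. Then
$$
\varphi(\exp(t\xi)x_0)=\varphi(\exp(-t\xi)x_0).
$$
An even smooth curve has zero velocity at $t=0$, so $\|\xi\|_\varphi=0$. By Proposition~\ref{prop_speed}(3), $\varphi$ is invariant under $\exp(\xi)$. By~\eqref{eq_generate} these elements generate $\N\times\N$, so $\varphi$ is constant. The image of $U$ is dense in $M$, and (3) follows.\qed

\section{Proof of Theorem~\ref{thm_volume}}\label{sec_volume}

\subsection{The homogeneous model}
Embed $SL(n,\R)$ in $L=SL(n+1,\R)$ as the upper left block. The matrix
$$
\omega=\mathrm{diag}(2,\dots,2,2^{-n})\in L
$$
commutes with $G$. Let $V$ be the space of real $(n+1)\times(n+1)$ matrices, with a Euclidean norm and with $L$ acting by left multiplication. Put $d=\dim V=(n+1)^2$.

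Choose a central division algebra over $\Q$ of degree $n+1$ which splits over $\R$. An order in it gives a lattice $V_\Z\subset V$. The group $V_\Z\cap L$ is a cocompact lattice in $L$~\cite[Section 6.8]{Mo}, and it preserves $V_\Z$. Let $\Lambda$ be a subgroup of finite index which fixes a point $q$ of order two in $\T_V=V/V_\Z$.

Put $r=nd+1$, $W=V^{\otimes r}$ and $\T_W=W/V_\Z^{\otimes r}$. Since $n+1$ does not divide $r$, the representation $V\oplus W$ of $L$ has no zero weight. In this section we let
$$
N=L\times_\Lambda(\T_V\times\T_W)=\big(L\ltimes(V\oplus W)\big)\big/\big(\Lambda\ltimes(V_\Z\oplus V_\Z^{\otimes r})\big).
$$
Let $\tilde L$ be the universal cover of $L$, which is two-sheeted, and let $P=\tilde L\ltimes(V\oplus W)$.

\begin{lemma}\label{lemma_mixing}
The action of $\tilde L$ on any connected finite cover of $N$ is mixing.
\end{lemma}

\begin{proof}
Each weight space of $V\oplus W$ is contracted by a diagonal element of $\tilde L$. By the Mautner phenomenon, an $\tilde L$-invariant $L^2$ function is therefore invariant under the transitive group $P$. So $\tilde L$ acts ergodically. An ergodic probability measure preserving action of a connected non-compact simple Lie group with finite center is mixing, by the Howe--Moore theorem~\cite[Chapter 2]{Zi}.
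\end{proof}

\subsection{The gluing}
Let $N_0=L\times_\Lambda(\{0\}\times\T_W)$, and let $\tau\colon N\to N$ be the translation by $q$ in the $\T_V$ coordinate. The map $\tau$ preserves volume and commutes with $P$. So $N_0$ and $\tau N_0$ are disjoint $L$-invariant submanifolds of codimension $d$. Put $U=N\setminus(N_0\cup\tau N_0)$.

For $v\in V$ and $w\in N_0$, let $\Psi(v,w)$ be the left translate of $w$ by $v$. Then $g\Psi(v,w)=\Psi(gv,gw)$ for $g\in L$. For small $v$, the map $\Psi$ parametrizes a tubular neighborhood of $N_0$, in which the volume is $dv\,dw$.

Let $\Sph$ be the unit sphere in $V$ and let $\e>0$ be small. Define $M$ by gluing $\Sph\times(-\e,\e)\times N_0$ to $U$ by the map
\begin{equation}\label{eq_gluing}
(u,s,w)\mapsto
\begin{cases}
\Psi(s^{1/d}u,w),& s>0,\\
\omega\tau\Psi(|s|^{1/d}u,w),& s<0.
\end{cases}
\end{equation}
The two halves go to disjoint punctured neighborhoods of $N_0$ and $\tau N_0$. So $M$ is a closed connected real analytic manifold. It is the union of $U$ and the hypersurface $\{s=0\}$.

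Since $\omega\tau$ commutes with $G$, an element $g\in G$ acts on both sides of the hypersurface by the same formula
\begin{equation}\label{eq_action2}
(u,s,w)\mapsto\big(gu/|gu|,\ |gu|^ds,\ gw\big).
\end{equation}
Hence the action on $U$ extends to a real analytic action on $M$. Since $\omega\tau$ preserves volume, the volume of $U$ is $\frac1d\,du\,ds\,dw$ on both sides. So it extends to an invariant positive analytic density on $M$. The action is mixing by Lemma~\ref{lemma_mixing}.

\subsection{Partial hyperbolicity}
Let $B$ be the manifold given by the same construction with $\T_W$ omitted. Then $M\to B$ is an equivariant bundle with fiber $\T_W$. Let $g\in G$ have an eigenvalue off the unit circle, and let $e^a$ and $e^b$ be the spectral radii of $g$ and $g^{-1}$. Since $\det g=1$, we have $\min(a,b)\ge(a+b)/n>0$. Put $\chi=d(a+b)$.

On the homogeneous part of $B$, in a right invariant framing, the derivative of $g$ is the linear map $\Ad g\oplus g$ of $\mathfrak l\oplus V$. Its spectral radius is $e^{a+b}$. On the hypersurface in $B$, formula~\eqref{eq_action2} holds with $w\in L/\Lambda$. The derivative of $g^m$ there is block diagonal, and the blocks have norms at most $\|g^m\|\|g^{-m}\|$, $\|g^m\|^d$ and $\|\Ad g^m\|$. By Lemma~\ref{lemma_growth}, both $g$ and $g^{-1}$ have growth rate at most $\chi$ on $B$.

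Left translations by $W$ trivialize the vertical bundle over $U$. Left translations by $W$ on $N_0$ trivialize it over $\Sph\times(-\e,\e)\times N_0$. By~\eqref{eq_gluing}, these trivializations agree for $s>0$ and differ by $\omega$ for $s<0$. In each of them the derivative of $g$ is the linear map $g|_W$.

Split $W$ as in Section~\ref{sec_proof}, according to the position of the moduli of the eigenvalues of $g|_W$ relative to $e^{\pm\chi}$. The matrix $\omega$ preserves this splitting, so we get a continuous invariant splitting $E^s\oplus E^0\oplus E^u$ of the vertical bundle. Its growth rates are those of $g|_W$. The spectral radii of $g|_W$ and $g^{-1}|_W$ are $e^{ra}$ and $e^{rb}$, and
$$
r\min(a,b)\ge\frac{nd+1}{n}(a+b)>\chi .
$$
So $E^s$ and $E^u$ are non-zero, and Lemma~\ref{lemma_ph} gives (1).

\subsection{Absence of factors}
Since $G$ contains a lattice, we may assume that $\Gamma$ is a lattice. Let $\varphi\colon M'\to Y$ be as in (2), and let $U_1,\dots,U_l$ be the components of the preimage of $U$ in $M'$. After passing to a subgroup of finite index we may assume that $\Gamma$ preserves each $U_i$.

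The set $N\setminus U$ has codimension at least three. So $U_i\to U$ extends to a connected finite covering $N_i\to N$, and the action of $\Gamma$ extends to $N_i$. Each $\gamma$ acts on $N_i$ as a preimage of $\gamma$ in $\tilde L$ composed with one of finitely many deck transformations, and deck transformations commute with $P$. Thus $N_i$ is an affine $\Gamma$-manifold, and it is mixing by Lemma~\ref{lemma_mixing}. Proposition~\ref{prop_speed} gives extensions $\varphi_i\colon N_i\to Y$ of $\varphi|_{U_i}$ and seminorms $\|\cdot\|_i$ on $\mathfrak p$.

Take a point of $M'$ over $(u,0,w)$. Near this point, the side $s>0$ lies in some $U_i$ and the side $s<0$ lies in some $U_j$. For $\xi\in\mathfrak l$ and small $t$, evaluate $\varphi$ on the lift of $(u,s,\exp(t\xi)w)$, and let $s$ tend to zero from either side. By~\eqref{eq_gluing} and the continuity of $\varphi$ on $M'$, we get
$$
\varphi_i(\exp(t\xi)x)=\varphi_j\big(\exp(t\Ad_\omega\xi)x'\big),
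$$
where $x\in N_i$ lies over $w$ and $x'\in N_j$ lies over $\omega\tau w$. Comparing speeds, we find that $\|\xi\|_i=\|\Ad_\omega\xi\|_j$. Every index occurs as $i$ for some choice of the point, and every index occurs as $j$. Hence
$$
\max_i\|\xi\|_i=\max_i\|\Ad_\omega\xi\|_i\qquad\text{for all }\xi\in\mathfrak l .
$$

Let $\xi$ be an off-diagonal matrix unit in the last row or the last column. Then $\Ad_\omega\xi=2^{\pm(n+1)}\xi$, so $\|\xi\|_i=0$ for all $i$. These matrices generate the Lie algebra $\mathfrak l$. By Proposition~\ref{prop_speed}(3) each $\varphi_i$ is $\tilde L$-invariant, and by Lemma~\ref{lemma_mixing} it is constant. So $\varphi$ takes finitely many values on a dense subset of the connected manifold $M'$, and it is constant.\qed

\section{Final remarks}

\subsection{The invariant measure in the Main Theorem}
In the coordinates of Section~\ref{sec_base}, the invariant density on $E$ vanishes like $|\zeta|^{2n-2}$. If the second coordinate in~\eqref{eq_beta} is replaced with $|v|^n$, the density becomes positive. However, the top normal exponent is then $n\,a(\gamma)$, which exceeds the top fiber exponent $2a(\gamma)$. This is why the construction does not give a volume preserving example.

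\subsection{Other lattices on simply connected manifolds}
An order in a division algebra of degree three gives a cocompact lattice in $SL(3,\R)$ and an embedding of this lattice in $SL(9,\Z)$. The representation $\R^9$ is a sum of three standard ones. So neither it, nor its symmetric square, nor their duals have non-zero invariant vectors, and Section~\ref{sec_proof} applies to the restricted action. The method needs an element whose spectral radius differs from that of its inverse. We do not know whether $Sp(4,\Z)$ has a partially hyperbolic action on a closed simply connected manifold.

\subsection{Accessibility and Anosov actions}
In all our examples the stable and unstable bundles are tangent to the torus fibers, so the partially hyperbolic elements are not accessible. The center bundle also carries non-zero Lyapunov exponents. The examples therefore do not meet the hypotheses of~\cite{DSVX}, and they leave the classification of Anosov actions untouched.

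\end{document}
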